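\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Slab}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\infl}{Inf}
\DeclareMathOperator{\uniq}{Uniq}
\DeclareMathOperator{\cut}{Cut}

\title[Sharp threshold in every dimension]{Sharp threshold for majority dynamics percolation \\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

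\begin{abstract}
We study the percolation model obtained by running majority dynamics on $\Z^d$, $d\geq2$, for a fixed time $t$ from a product measure. We prove that the probability of crossing a box of side $n$ passes from zero to one in a window of size $\exp\{-\gamma(\log n)^{1/4}\}$ around the critical density $p_c(t)$, where $\gamma$ depends only on $d$. At distance $\varepsilon$ from $p_c(t)$, the subcritical decay length and the thickness of a percolating slab are both at most $\exp\{C\log^4(1/\varepsilon)\}$. The results hold for all attractive symmetric finite-range spin systems with a non-trivial threshold, including zero-temperature Glauber dynamics and the voter model. Planar arguments are replaced by a proof that the spectral sample of a connection threshold branches on many scales.
\end{abstract}

\maketitle

\section{Introduction}

Randomized algorithms have led to proofs of sharpness for many dependent percolation models~\cite{drt1,drt2}. Good bounds on the width of the critical window are harder to obtain, and for dependent models they usually rest on planar Russo-Seymour-Welsh theory. Alves and Baldasso~\cite{alb} proved such a bound for two-dimensional majority dynamics and for the voter model. They predicted that their results extend to all dimensions and to a wide class of particle systems, and singled out zero-temperature Glauber dynamics. Here we prove a threshold theorem in that generality, with a quasi-polynomial window.

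In majority dynamics, every site of $\Z^d$ is open or closed. At rate one, it adopts the state held by most of its neighbors, and ties leave it unchanged. More generally, by a \emph{spin system} we mean a Markov process on $\{0,1\}^{\Z^d}$ with single-site flips whose rates have finite range, are invariant under the automorphisms of $\Z^d$, and are attractive: the rate of opening a site is increasing in the configuration, and the rate of closing it is decreasing. Other examples are Glauber dynamics for the Ising model at any temperature, the voter model and the contact process. Let $\P_{p,t}$ be the law at time $t$ when the sites are initially open independently with probability $p$, and set
\begin{equation}
p_c(t)=\inf\big\{p\in[0,1]:\P_{p,t}[\text{there is an infinite open path}]>0\big\}.
\end{equation}
We have $0<p_c(t)<1$ whenever both constant configurations are absorbing (see Section~\ref{sec:properties}). This covers majority dynamics, zero-temperature Glauber dynamics and the voter model.

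For $\lambda>0$, let $H(\lambda n,n)$ be the event that an open path inside $[1,\lambda n]\times[1,n]^{d-1}$ joins the two faces orthogonal to the first axis.

\begin{teo}\label{t:window}
For each $d\geq2$ there exists $\gamma=\gamma(d)>0$ with the following property. Consider a spin system on $\Z^d$ and a time $t\geq0$ such that $0<p_c(t)<1$, and let $\varepsilon_n=\exp\{-\gamma(\log n)^{1/4}\}$. Then, for every $\lambda>0$,
\begin{equation}\label{eq:window}
\lim_{n\to\infty}\P_{p_c(t)-\varepsilon_n,t}[H(\lambda n,n)]=0
\quad\text{and}\quad
\lim_{n\to\infty}\P_{p_c(t)+\varepsilon_n,t}[H(\lambda n,n)]=1.
\end{equation}
\end{teo}

The same proof bounds the correlation length on both sides of the critical point. Write $\Slab_L=\Z^2\times[-L,L]^{d-2}$.

\begin{teo}\label{t:length}
For each $d\geq2$ there exists $C=C(d)$ such that, with $L(\varepsilon)=\exp\{C\log^4(1/\varepsilon)\}$, the following holds in the setting of Theorem~\ref{t:window}. For all sufficiently small $\varepsilon>0$ and all $n\geq1$,
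\begin{equation}\label{eq:decay}
\P_{p_c(t)-\varepsilon,t}\big[\text{an open path joins $0$ to distance $n$}\big]\leq Ce^{-n/L(\varepsilon)},
\end{equation}
and
\begin{equation}\label{eq:slab}
\P_{p_c(t)+\varepsilon,t}\big[\Slab_{L(\varepsilon)}\text{ contains an infinite open path}\big]>0.
\end{equation}
\end{teo}

\begin{remark}
The window $\varepsilon_n$ is smaller than every negative power of $\log n$, but it is not polynomial in $n$, as the planar window of~\cite{alb} is. We do not prove a polynomial window for $d\geq3$, and we have not optimized the exponent $1/4$. On the other hand, $\gamma$ depends neither on the dynamics nor on $t$.
\end{remark}

\begin{remark}
The dynamics plays a small role in the proof. Theorem~\ref{t:general} extends Theorem~\ref{t:window} to a general class of increasing, approximately local functions of independent random variables.
\end{remark}

\medskip
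\noindent\textbf{Overview of the proofs.}
At scale $n$, the configuration agrees with high probability with a model whose range of dependence $T$ is a power of $\log n$. We add to it independent open boxes of side of order $T$, with intensity $s$. Up to powers of $T$, this is no stronger than increasing $p$ by $s$. It is therefore enough to show that a model with polynomially likely arms becomes supercritical once $s$ is a small power of $\kappa=\exp\{-\gamma_0(\log n)^{1/4}\}$.

The first part of the proof is geometric. Sprinkling lets a cluster absorb part of the clusters of an independent copy. By iterating this operation and applying a Fourier argument, we show that any two points are connected locally with probability at least $\delta=\exp\{-C\gamma_0(\log n)^{3/4}\}$. It follows that, after sprinkling, the crossings of an annulus of aspect ratio $M\approx\delta^{-14}$ are connected to one another with high probability.

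These connections may pass through the center of the annulus, so a small box could still separate two large sets. The second part shows that this cannot be almost certain, whatever happens outside a box $M^3$ times larger. Otherwise, the FKG inequality would force a positive density of trifurcations.

The third part turns this into a variance bound. We view the value of $s$ at which two boxes become connected as a point of a Hilbert space, in which $s$ and $s'$ are at squared distance $|s-s'|^{3/2}$. By the second part, a positive fraction of the boxes that meet its spectral sample have another such box nearby. The sum of the influences of boxes thus decreases by a constant factor whenever the scale is multiplied by $M^4$. There are of order $\log n/\log M$ such steps, which gives a gain of a power of $\kappa$. A static renormalisation concludes the proof.

\medskip
\noindent\textbf{Related works.}
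Percolation in majority dynamics was introduced by Amir and Baldasso~\cite{ab}. Planar sharpness results for particle systems appear in~\cite{alb,aabt,vdb}, and Beekenkamp~\cite{bee} considers the subcritical phase for the contact process in all dimensions.

For Bernoulli percolation, slab percolation is the theorem of Grimmett and Marstrand~\cite{gm}, with recent proofs in~\cite{cmt,derst}. The closest predecessor of our results is the quantitative version by Duminil-Copin, Kozma and Tassion~\cite{dkt}. They bound the Bernoulli correlation length by $\exp\{C\varepsilon^{-2}\}$ in every dimension, which corresponds to a window of size $(\log n)^{-1/2}$. Qualitative supercritical sharpness is known for several dependent models, among them level sets of the Gaussian free field~\cite{dgrs} and Voronoi percolation~\cite{ds}. The gluing inequality conjectured by Kozma and Nitzan~\cite{kn} has recently been proved; see the accounts~\cite{br,gouere}, and~\cite{jls} for the random-cluster model. We know of no version of it for the measures $\P_{p,t}$, and we do not use it.

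Several ideas below are borrowed. Exploring a cluster and sprinkling its boundary comes from~\cite{gm}. Uniqueness after sprinkling is due to Benjamini and Tassion~\cite{bt}. Our proof of it differentiates the susceptibility, as in~\cite{an}, and uses a two-point lower bound, as in~\cite{cerf}. The trifurcation count is that of Burton and Keane~\cite{bk}. Controlling isolated parts of a spectral sample through events in annuli is an idea of Garban, Pete and Schramm~\cite{gps}. The averaging that removes boundary effects is in the spirit of~\cite{bks}, and the final renormalisation is similar to those in~\cite{cmt,derst}.

\medskip
\noindent\textbf{Open problems.}
A polynomial window would follow from our argument if Proposition~\ref{prop:cut} held with a bounded aspect ratio and a polynomially small $\kappa$. We do not treat the limit $t\to\infty$, the behavior at $p_c(t)$, or the size of finite clusters above $p_c(t)$.

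\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:properties} collects basic facts. Section~\ref{sec:construction} introduces the sprinkled model and states the main estimate, Proposition~\ref{prop:main}. Its proof occupies Sections~\ref{sec:two_point} to~\ref{sec:influence}. Theorems~\ref{t:window} and~\ref{t:length} are deduced in Section~\ref{sec:thresholds}, and Section~\ref{sec:further} treats more general models.

\section{Basic properties}\label{sec:properties}

Distances are in the supremum norm $|\cdot|$. We write $B(x,r)$ for the ball of radius $r$ around $x$ in $\Z^d$, $\partial B(x,r)$ for the corresponding sphere, and $B_r=B(0,r)$. A vertex $x$ has an \emph{arm of length $r$} if an open path joins it to $\partial B(x,r)$. The probability of this event is denoted by $\theta_r$. Unless stated otherwise, the constants $c$ and $C$ depend only on $d$ and may change from line to line.

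\medskip
\noindent\textbf{Influences and the OSSS inequality.}
Let $f$ be a bounded function of finitely many independent variables indexed by vertices. Let $f^Q$ be its value after the variables in $Q$ are resampled, and put $\infl_x(f)=\E|f-f^{\{x\}}|$. If an event $E$ depends only on the variables in $Q$, then
\begin{equation}\label{eq:cov}
\cov(f,\one_E)=\E[(f-f^Q)\one_E]\leq\E|f-f^Q|\leq\sum_{x\in Q}\infl_x(f).
\end{equation}
Suppose that $f$ is $\{0,1\}$-valued and is determined by a randomized algorithm that queries each variable with probability at most $\rho$. The OSSS inequality (\cite{osss}; see~\cite{drt1} for general product spaces) states that
\begin{equation}\label{eq:osss}
\var(f)\leq\rho\sum_x\infl_x(f).
\end{equation}

\medskip
\noindent\textbf{Local factors.}
Let $(U_x)_{x\in\Z^d}$ be i.i.d.\ variables in a partially ordered space, whose common law is positively associated. The FKG inequality then holds for increasing functions of $U$, also when some coordinates are fixed. A \emph{local factor of range $T\geq2$} is a site configuration $\eta$ such that each $\eta(x)$ is an increasing function of $(U_y)_{y\in B(x,T)}$, and whose law is invariant under the automorphisms of $\Z^d$.

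For a local factor and any $k\geq T$,
\begin{equation}\label{eq:criterion}
k^d\theta_k\leq c\quad\text{implies}\quad\theta_m\leq Ce^{-cm/k}\text{ for all }m.
\end{equation}
This is the usual Peierls argument. The cubes of a tiling of side $k$ that contain a vertex with an arm of length $k$ form a $C$-dependent process of density at most $k^d\theta_k$.

A family of local factors of range $T$, indexed by $p$ in an interval, is \emph{$K$-regular} if, for every increasing event $E$ depending on finitely many sites of $\eta$, the function $p\mapsto\P_p[E]$ is $C^1$ and
\begin{equation}\label{eq:regular}
\sum_x\infl_x(\one_E)\leq K\,\partial_p\P_p[E].
\end{equation}

\medskip
\noindent\textbf{Graphical construction.}
Consider a spin system with rates bounded by $c_*$. Let $U_x$ consist of the initial state of $x$ and two independent unit-intensity Poisson processes on $[0,t]\times[0,c_*]$, called birth and death marks. At a birth mark $(u,h)$, the site is opened at time $u$ if $h$ is at most its opening rate given the other sites. Death marks close it in the same way. We declare that $U_x$ increases when the initial state is raised, birth marks are added or death marks are removed. Its law is positively associated~\cite{lp}, and the process is increasing in $U$.

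Let $\underline\eta^T(x)$ and $\overline\eta^T(x)$ be the state of $x$ at time $t$ when all sites outside $B(x,T)$ are held closed and open, respectively. These are local factors of range $T$, and the true configuration $\eta_t$ lies between them.

\begin{lemma}\label{lemma:truncation}
We have $\P[\underline\eta^T(0)\neq\overline\eta^T(0)]\leq C'e^{-T}$, where $C'$ depends only on the spin system and $t$. The family $\underline\eta^T$, indexed by the initial density, is $e^{2c_*t}$-regular.
\end{lemma}

\begin{proof}
If the rates have range $r_0$, a disagreement requires $k=\lfloor T/r_0\rfloor$ marks with decreasing times, starting at the origin and each within distance $r_0$ of the previous one. The expected number of such sequences is at most $(2c_*t|B_{r_0}|)^k/k!$.

Let $E$ be increasing, and let $D_x$ be the difference between the values of $\one_E$ when $x$ is held open and when it is held closed throughout $[0,t]$. By attractiveness, $\infl_x(\one_E)\leq\E[D_x]$. With probability $e^{-2c_*t}$, independently of $D_x$, there is no mark at $x$. In that case, the initial state of $x$ is pivotal if $D_x=1$. Russo's formula gives~\eqref{eq:regular}.
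\end{proof}

If both constant configurations are absorbing, the lemma gives
\[
\P[\overline\eta^T(0)=1]\leq p|B_T|+C'e^{-T},\qquad \P[\underline\eta^T(0)=0]\leq(1-p)|B_T|+C'e^{-T}.
\]
Peierls arguments on cubes of a large side $T$ then show that $0<p_c(t)<1$.

\section{The sprinkled construction}\label{sec:construction}

Let $\eta$ be a local factor of range $T$, and let $(V_z)_{z\in\Z^d}$ be independent exponential variables of mean one. For $s\geq0$, define a bond configuration $\omega_s$ as follows. A nearest-neighbor edge is \emph{$s$-open} if both its endpoints are open in $\eta$, or if both lie in a box $B(z,3T)$ with $V_z\leq s$. The open paths of $\omega_0$ are those of $\eta$. We write $\P_s$ for the law of $\omega_s$, and $\{S\lra S'\text{ in }D\}$ for the event that an open path in $D$ joins $S$ to $S'$.

The configuration is an increasing function of the independent variables $W_x=(U_x,-V_x)$, so the FKG inequality holds. The edges at $y$ are determined by $W$ on $B(y,3T)$. The variable $W_x$ affects only edges inside $B(x,3T)$, and all of them are open when $V_x\leq s$. Let $f$ be an increasing function of finitely many edges, and let $f_x$ be its value when all edges of $B(x,3T)$ are opened. Then $\infl_x(f)\leq2\E_s[f_x-f]$, and hence
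\begin{equation}\label{eq:russo}
\sum_x\infl_x(f)\leq2\sum_x\E_s[f_x-f]=2\,\partial_s\E_s[f].
\end{equation}

We use two ways of creating connections. The first one joins two prescribed vertices.

\begin{lemma}\label{lemma:plant}
Let $f$ be a function of the partition of a finite set $D$ into its clusters, which does not decrease when classes are merged. Let $f^{xy}$ be its value after the classes of $x$ and $y$ are merged. If $E$ is an increasing event on which $x\lra y$ in $D$, then
\[
\cov(f,\one_E)\geq\P[E]\,\E[f^{xy}-f].
\]
\end{lemma}

\begin{proof}
The function $f^{xy}$ is increasing and equals $f$ on $E$. By the FKG inequality, $\E[f\one_E]=\E[f^{xy}\one_E]\geq\P[E]\,\E[f^{xy}]$.
\end{proof}

The second one attaches vertices to a cluster that has already been explored.

\begin{lemma}\label{lemma:glue}
Let $\mathcal K$ be the cluster of a given vertex in the restriction of $\omega_s$ to a finite set, and let $0<\kappa\leq1$. One can construct $(\omega_s,\omega_{s+\kappa})$ together with a configuration $\omega'$ of law $\P_s$ and i.i.d.\ Bernoulli variables $(\zeta_z)$ of mean at least $\kappa/2$, so that $\mathcal K$, $\omega'$ and $\zeta$ are independent and the following holds.

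To each path $\Gamma$ from a vertex $y$ to $\mathcal K$ corresponds a vertex $z=z(\Gamma,\mathcal K)$ within distance $3T$ of $\Gamma$. If $\Gamma$ is open in $\omega'$ and $\zeta_z=1$, then $y$ is joined to $\mathcal K$ by an $(s+\kappa)$-open path within distance $6T$ of $\Gamma$.
\end{lemma}

In the latter case we say that $y$ is \emph{attached}.

\begin{proof}
Take independent copies $W$ and $W'$, and use them to define $\mathcal K$ and $\omega'$, respectively. The event $\{\mathcal K=\mathcal K_0\}$ depends only on $W$ in $\mathcal K_0+B_{3T}$. Thus the field equal to $W$ on $\mathcal K+B_{3T}$ and to $W'$ elsewhere has the correct law and the same cluster $\mathcal K$. Use this field to define $\omega_s$. Obtain $\omega_{s+\kappa}$ by opening the boxes $B(z,3T)$ with $\zeta_z=1$, where $\zeta_z$ has mean $1-e^{-\kappa}$.

Let $y'$ be the first vertex of $\Gamma$ within distance $6T$ of $\mathcal K$. The edges of $\Gamma$ up to $y'$ have the same state in $\omega'$ and in $\omega_s$. Choose $z$ so that $B(z,3T)$ contains $y'$ and a vertex of $\mathcal K$.
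\end{proof}

Next, we compare sprinkling with an increase of the parameter.

\begin{lemma}\label{lemma:transfer}
Consider a $K$-regular family of range $T$, and a parameter $p$ at which the hypothesis of~\eqref{eq:criterion} fails for $k=3T$. For all finite sets $S$, $S'$, $D$ and all $s\geq0$,
\[
\P_{p,s}[S\lra S'\text{ in }D]\leq\P_{p+KT^Cs,\,0}[S\lra S'\text{ in }D+B_{20T}],
\]
as long as $p+KT^Cs$ belongs to the parameter interval. Here $\P_{p,s}$ is the law of $\omega_s$ at parameter $p$.
\end{lemma}

\begin{proof}
We have $\theta_{3T}\geq cT^{-d}$. So an edge is $0$-open with probability at least $T^{-C}$, and for each $h\leq3T$ some vertex of $B_h$ with first coordinate $h$ is joined to $0$ in $B_h$ with probability at least $T^{-C}$. Reflection and the FKG inequality give a similar bound for joining $0$ to $2he_1$. We combine the coordinate directions. For $|x-y|\leq6T$, the event $E_{xy}$ that a $0$-open path in $B(x,10T)$ joins $x$ to $y$ then has probability at least $T^{-C}$. This remains true at larger parameters.

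Sprinkle only the boxes centered in $D+B_{3T}$, and let $f$ be the indicator of $\{S\lra S'\text{ in }D+B_{20T}\}$. We have $f_z-f\leq\sum_{x,y\in B(z,3T)}(f^{xy}-f)$. Apply Lemma~\ref{lemma:plant} with the events $E_{xy}$, then~\eqref{eq:cov} for the variables $U$, and finally~\eqref{eq:regular} conditionally on $V$. This gives $\partial_s\E[f]\leq KT^C\partial_p\E[f]$. Hence $\E[f]$ is non-decreasing along the segment from $(p,s)$ to $(p+KT^Cs,0)$.
\end{proof}

We can now state the main estimate. Given $n$ and $\gamma_0>0$, set
\begin{equation}\label{eq:parameters}
N=\lceil\log n\rceil,\qquad\kappa=\kappa(n)=\exp\{-\gamma_0N^{1/4}\},\qquad\sigma=\lfloor n^{1/4}\rfloor.
\end{equation}

\begin{prop}\label{prop:main}
There exists $\gamma_0=\gamma_0(d)>0$ such that the following holds for every $A>0$ and all $n\geq n_0(d,A)$. Let $\eta$ be a local factor of range $T\leq N^A$ with
\begin{equation}\label{eq:H}
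\theta_n\geq n^{-2d}.
\end{equation}
Then, for $s_*=\kappa^{1/5}$ and all $k\geq n$:
\begin{enumerate}[(a)]
\item $\P_{s_*}[B_\sigma\lra\partial B_k\text{ in }\Slab_{\sqrt n}]\geq1-\kappa^c$;
\item $\P_{s_*}[S\lra\partial B_k]\geq\P_0[\text{a vertex of $S$ has an arm of length $n$}]-\kappa^c$ for every $S\subset B_\sigma$;
\item the tube $[-n^2,n^2]\times[-\sqrt n,\sqrt n]^{d-1}$ has an $s_*$-open lengthwise crossing with probability at least $1-1/n$.
\end{enumerate}
\end{prop}

The hypotheses of this proposition are in force in Sections~\ref{sec:two_point} to~\ref{sec:influence}. We choose $\gamma_0$ in Section~\ref{sec:influence}, and no constant depends on it before then. We always take $n$ large. In particular, any fixed power of $T$ or $N$ is smaller than any fixed positive power of $1/\kappa$.

\section{Two-point estimates}\label{sec:two_point}

\begin{lemma}\label{lemma:arm}
For $s\geq\kappa$ and $1\leq r\leq\sqrt n$, the origin is joined inside $B_r$ to any given face of $B_r$ with $\P_s$-probability at least $\kappa^2$.
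\end{lemma}

\begin{proof}
Write $\theta_k(s)$ for the arm probabilities of $\omega_s$, and let $\bar\theta=\frac1n\sum_{k=0}^n\theta_k(\kappa)$. As in~\cite{drt2}, we determine $\{0\lra\partial B_n\}$ by exploring the clusters of $\partial B_j$, with $j$ uniform in $\{1,\dots,n\}$. The variable $W_x$ is queried only if some vertex of $B(x,3T)\cap B_n$ is connected to $\partial B_j$. For $s\leq\kappa$, this has probability at most $CT^d\bar\theta$. By~\eqref{eq:osss} and~\eqref{eq:russo},
\[
\theta_n(s)\big(1-\theta_n(s)\big)\leq CT^d\,\bar\theta\,\theta_n'(s).
\]
In view of~\eqref{eq:H}, either $\theta_n(\kappa)\geq1/2$ or $\bar\theta\geq c\kappa/(T^dN)$. In both cases $\theta_{\lfloor\sqrt n\rfloor}(\kappa)\geq2d\kappa^2$, and symmetry concludes the proof.
\end{proof}

Put $J=\lceil\sqrt N\rceil$ and $s_0=N\kappa$.

\begin{prop}\label{prop:two_point}
There exists $C_1=C_1(d)\geq1$ such that, with $\delta=\kappa^{C_1J}$,
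\[
\P_s[0\lra v\text{ in }B_{Nr}]\geq\delta
\]
whenever $s\geq s_0$, $n^{1/50}\leq r\leq n^{2/5}$ and $|v|\leq r$.
\end{prop}

\begin{proof}
It suffices to consider integers $r\in[n^{1/50},\sqrt n]$ and prove the bound for $\|v\|_1\leq r/4$, with the connection taking place in $B_{CJr}$.

\smallskip
\emph{Step 1: many good displacements.}
Let $m=\lceil e^J\rceil$, $I=2dJ$ and $\tau_*=\kappa^{4I}/(2m)$. Let $G_1$ be the set of integers $h\in[-r,r]$ such that
\[
\P_{(I+1)\kappa}[0\lra v\text{ in }B_{2Ir}]\geq\tau_*\quad\text{for some $v$ with }v_1=h.
\]
This set is symmetric and contains $0$. We claim that $|G_1|>r/m$.

Suppose not. Then we can greedily choose $h_1,\dots,h_m\in\{0,\dots,r\}$ with $h_l-h_{l'}\notin G_1$ for $l\neq l'$. Let $\mathcal K_i$ be the cluster of the origin in $\omega_{(i+1)\kappa}$ restricted to $B_{2ir}$, and set
\[
u_i=m^{-i}\,\E\big[\min(|\mathcal K_i|,m^i)\big].
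\]
We show by induction that $u_i\geq\kappa^{4i}$ for $i\leq I$, starting from $u_0=1$.

Let $i<I$, and apply Lemma~\ref{lemma:glue} to the cluster $\mathcal K$ of the origin in $B_r$ at level $(i+1)\kappa$. By Lemma~\ref{lemma:arm}, with probability at least $\kappa^2$ it contains vertices $a_1,\dots,a_m$ with first coordinates $h_1,\dots,h_m$. Condition on such a $\mathcal K$, and let $\mathcal K'_l$ be the $\omega'$-cluster of $a_l$ in $B(a_l,2ir)$. By the choice of the $h_l$, two of these clusters intersect with probability less than $\tau_*$. From each $\mathcal K_l'$ that meets none of the others, select $\min(|\mathcal K'_l|,m^i)$ vertices. At most $m^{i+1}$ vertices are selected, and their expected number is at least $m^{i+1}(u_i-m\tau_*)$. Each is attached with conditional probability at least $\kappa/2$, and then belongs to $\mathcal K_{i+1}$. Therefore
\[
u_{i+1}\geq\tfrac12\kappa^3(u_i-m\tau_*)\geq\kappa^{4(i+1)}.
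\]
It follows that $|B_{2Ir}|\geq(m\kappa^4)^I\geq e^{JI/2}\geq n^d$, which is false. The claim is proved.

Let $G=\{2h:h\in G_1\}^d$, so that $|G|\geq(r/m)^d$. For $h\in G_1$, reflection in the hyperplane $\{x_1=h\}$ and the FKG inequality join $0$ to $2he_1$ with probability at least $\tau_*^2$. Define
\[
\tau_i(v)=\P_{(I+1+i)\kappa}[0\lra v\text{ in }B_{(2I+6+2i)r}].
\]
Concatenating $2d$ such connections gives $\tau_0\geq\tau_*^{4d}$ on $G+G$. Hence
\begin{equation}\label{eq:tau_zero}
\tau_0\geq\tau_*^{4d}\,|G|^{-1}\,\one_G*\one_G.
\end{equation}

\smallskip
\emph{Step 2: all displacements.}
Let $\mathcal K$ be the cluster of $v$ in $B(v,r)$ at level $(I+1+i)\kappa$. Suppose that, on an event of probability at least $\kappa^2$ determined by $\mathcal K$, we pick a random vertex $v+a\in\mathcal K$. Let $\nu$ be the conditional law of $a$. In Lemma~\ref{lemma:glue}, the configuration $\omega'$ joins $0$ to $v+a$ with conditional probability $\tau_i(v+a)$, so
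\begin{equation}\label{eq:convolve}
\tau_{i+1}(v)\geq\kappa^4\sum_a\nu(a)\,\tau_i(v+a).
\end{equation}
We use three choices, none of whose laws depends on $v$:
\begin{itemize}
\item $a=0$;
\item $a=\pm e_j$;
\item on the event that $\mathcal K$ reaches the face in direction $\pm e_j$, choose $h$ uniformly in $\{1,\dots,r\}$, and then $v+a$ uniformly among the vertices of $\mathcal K$ with $a_j=\pm h$.
\end{itemize}
Let $\nu_i$ be the mixture of these laws with weights $\frac12,\frac14,\frac14$ and a uniform direction $\pm e_j$. It is symmetric, it is supported on $B_r$, and it satisfies~\eqref{eq:convolve}. Its Fourier transform satisfies $0\leq\hat\nu_i\leq1$. Moreover,
\begin{equation}\label{eq:gap}
\hat\nu_i(\xi)\leq1-c\quad\text{for }\xi\in[-\pi,\pi]^d\text{ with }|\xi|\geq2/r.
\end{equation}
Indeed, suppose that $|\xi_j|\geq2/r$. If $|\xi_j|\geq\pi/2$, the second choice gives the bound. Otherwise, consider the third choice in direction $e_j$. Changing the signs of all other coordinates of $a$ produces a vector $\tilde a$ with the same law, and $a+\tilde a=2he_j$. Thus
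\[
4\,\E[1-\cos(\xi\cdot a)]\geq\E[1-\cos(2h\xi_j)]\geq1-\frac1{r|\sin\xi_j|}\geq1-\frac\pi4.
\]

Set $g=\one_G*\one_G*\nu_0*\dots*\nu_{i-1}$. Since $\hat g\geq0$, the maximum of $g$ is at the origin. As $g$ has total mass $|G|^2$ and is supported on $B_{(i+4)r}$, we get $g(0)\geq|G|(Cim)^{-d}$. Let $\|v\|_1\leq r/4$, so that $1-\cos(\xi\cdot v)\leq1/8$ when $|\xi|<2/r$. Fourier inversion, \eqref{eq:gap} and Parseval's identity give
\[
g(0)-g(v)\leq\tfrac18g(0)+2(1-c)^i|G|.
\]
For $i=CJ$ with a large enough integer $C$, this yields $g(v)\geq g(0)/2$. By~\eqref{eq:tau_zero} and~\eqref{eq:convolve},
\[
\tau_i(v)\geq\tfrac12\kappa^{4i}\tau_*^{4d}(Cim)^{-d}\geq\kappa^{C_1J}.
\]
Finally, the level used is $(I+1+i)\kappa\leq s_0$.
\end{proof}

Observe that $\log(1/\delta)\leq C\gamma_0N^{3/4}$. In particular, $1/\delta$ is smaller than any fixed positive power of $n$.

\section{Uniqueness after sprinkling}\label{sec:uniqueness}

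We first show that every long path acquires a large volume.

\begin{lemma}\label{lemma:fat}
Let $s\geq s_0$ and $n^{1/40}\leq\ell\leq n^{2/5}$. Outside an event of probability $n^{-2d}$, if the origin has an $s$-open arm of length $\ell$, then its cluster in $\omega_{s+\kappa}$ restricted to $B_{2\ell}$ has at least $\delta^{3d}\ell^d$ vertices.
\end{lemma}

\begin{proof}
Let $r=\lceil\delta^3\ell\rceil$. Apply Lemma~\ref{lemma:glue} to the cluster $\mathcal K$ of the origin in $B_\ell$, and condition on a value of $\mathcal K$ that reaches $\partial B_\ell$. It contains at least $\delta^{-3}/(7N)$ vertices $a_l$ at mutual distance at least $3Nr$. For each $y\in B(a_l,r)$ that is joined to $a_l$ by an $\omega'$-open path in $B(a_l,Nr)$, use the first such path in a fixed order. Let $X_l$ be the proportion of the vertices of $B(a_l,r)$ attached in this way.

The variables $X_l\in[0,1]$ are conditionally independent, and have mean at least $\kappa\delta/2$ by Proposition~\ref{prop:two_point}. Their sum has mean at least $1/\delta$. By the Chernoff bound, it is smaller than one with probability at most $e^{-c/\delta}\leq n^{-2d}$.
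\end{proof}

Set $M=\lceil\delta^{-14}\rceil$. Let $\uniq_s(x,r)$ be the event that any two vertices of $B(x,r)$ with $s$-open arms of length $Mr$ are joined by an $(s+\kappa)$-open path in $B(x,10Mr)$.

\begin{prop}\label{prop:unique}
For $n^{1/40}\leq r\leq n^{1/3}$,
\[
\int_{s_0}^1\P\big[\uniq_s(0,r)^c\big]\dd s\leq\kappa^2.
\]
\end{prop}

\begin{proof}
Let $R=Mr$. Let $\mathcal D(y,v)$ be the event that $y$ and $y+v$ are not connected in $B(y,9R)$, and that each has a cluster of at least $\delta^{3d}R^d$ vertices in $B(y,3R)$.

Suppose that the conclusion of Lemma~\ref{lemma:fat} holds at all vertices of $B_r$, for $\ell=r$ and for $\ell=R$. If $\uniq_s(0,r)$ fails, then $\omega_{s+\kappa}\in\mathcal D(y,y'-y)$ for at least $\delta^{6d}r^{2d}$ pairs $y,y'\in B_{3r}$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\P\big[\uniq_s(0,r)^c\big]\leq n^{-d}+C\delta^{-6d}r^{-d}\sum_{|v|\leq6r}\P_{s+\kappa}[\mathcal D(0,v)].
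\end{equation}

Fix $|v|\leq6r$ and $s\geq s_0$. Let $f\leq|B_{4R}|^2$ be the sum of the squared sizes of the clusters in $B_{4R}$. For $y\in B_R$, on $\mathcal D(y,v)$, merging the clusters of $y$ and $y+v$ increases $f$ by at least $\delta^{6d}R^{2d}$. The event $E_y=\{y\lra y+v\text{ in }B(y,6Nr)\}$ has probability at least $\delta$ and depends only on $W$ in $B(y,7Nr)$. Lemma~\ref{lemma:plant}, \eqref{eq:cov} and~\eqref{eq:russo} give
\[
|B_R|\,\delta^{6d+1}R^{2d}\,\P_s[\mathcal D(0,v)]\leq\sum_{y\in B_R}\cov(f,\one_{E_y})\leq2|B_{7Nr}|\,\partial_s\E_s[f].
\]
Hence $\int_{s_0}^\infty\P_s[\mathcal D(0,v)]\dd s\leq CN^d\delta^{-6d-1}M^{-d}$. By~\eqref{eq:markov}, the integral in the statement is at most $n^{-d}+CN^d\delta^{2d-1}\leq\kappa^2$.
\end{proof}

\section{Cut boxes}\label{sec:cut}

Let $n^{1/40}\leq r\leq n^{1/10}$ and $R=M^3r$. Write $b_x=B(x,2r)$. A path is \emph{off $b_x$} if it uses no edge with both endpoints in $b_x$. Let $\Lambda\supset B_R$ be finite, and let $S,S'\subset\Lambda\setminus B_R$. Connections to $S$ and $S'$ are always taken inside $\Lambda$. Define
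\[
\cut(s)=\left\{\begin{array}{c}\text{$S$ and $S'$ are both joined to $b_0$ by $s$-open paths,}\\ \text{and no $(s+3\kappa)$-open path off $b_0$ joins $S$ to $S'$}\end{array}\right\}.
\]
This event does not depend on the variables in $B_r$.

\begin{prop}\label{prop:cut}
Fix arbitrary values of $W$ outside $B_R$, and let $\P^\circ$ be the resulting conditional law. For every $s\in[s_0,1-3\kappa]$,
\[
\P^\circ[\cut(s)]\leq1-10^{-3}.
\]
\end{prop}

\begin{proof}
Suppose that the bound fails. By Proposition~\ref{prop:unique}, with $k=40Mr$, there exists $s_1\in[s,s+\kappa]$ such that, for $s_2=s_1+\kappa$,
\begin{equation}\label{eq:good_level}
\P\big[\uniq_{s_1}(0,3k)^c\big]+\P\big[\uniq_{s_2}(0,3r)^c\big]\leq2\kappa.
\end{equation}
The edges of $B_{R/2}$ have the same law under $\P^\circ$ and under $\P$. We will use this to find a positive density of trifurcations under $\P$.

\smallskip
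\emph{Step 1: the two sources cannot both be likely to visit a box.}
For $x$ in the connected set $\Sigma=\{x:k\leq|x|\leq2k\}$, let $u(x)$ be the $\P^\circ$-probability that an $s_2$-open path off $b_0$ joins $S$ to $b_x$. Define $u'(x)$ in the same way for $S'$.

Let $x,x'\in\Sigma$ be equal or adjacent. Suppose that $S$ reaches $b_x$, that $S'$ reaches $b_{x'}$, and that $\uniq_{s_2}(x,3r)$ occurs. Since $B(x,30Mr)$ is disjoint from $b_0$, the event $\cut(s)$ then fails. By the FKG inequality,
\[
u(x)u'(x')\leq10^{-3}+2\kappa\leq20^{-2}.
\]
Thus $\{u>1/20\}$ and $\{u'>1/20\}$ are disjoint and not adjacent. In particular, $\min(u,u')\leq1/20$ on $\Sigma$. Since $\Sigma$ is connected, one of the following holds:
\begin{enumerate}[(i)]
\item one of the functions $u$, $u'$ is at most $1/20$ on all of $\Sigma$;
\item both are at most $1/20$ at some $x_*\in\Sigma$.
\end{enumerate}
Put $X=\{-ke_1,0,ke_1\}$ in case (i), and $X=\{0,x_*\}$ otherwise. Differences of distinct points of $X$ lie in $\Sigma$.

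\smallskip
\emph{Step 2: three branches.}
A \emph{branch} at $x\in X$ is an $s_1$-open path off $b_x$, inside $B(x,R/2)$, from $b_x$ to the boundary of that ball. Its \emph{component} is the set of vertices joined to it by $s_2$-open paths off $b_x$ inside the same ball. The branch is \emph{pendant} if its component meets no $b_y$ with $y\in X\setminus\{x\}$.

On $\cut(s)$, the paths from $S$ and $S'$ provide two branches at the origin with distinct components. These meet $b_y$, for $y\in\Sigma$, with probabilities at most $u(y)$ and $u'(y)$. The existence of branches with prescribed avoidance properties depends only on the edges of $B_{R/2}$. We may therefore pass to $\P$ and translate.

In case (i), each point of $X$ has a pendant branch with probability at least $1-10^{-3}-2/20$. In case (ii), the same bound holds for the existence of two pendant branches at $0$ with distinct components. It also holds for the existence of a pendant branch at $x_*$, because $\min(u,u')(-x_*)\leq1/20$. In either case, with probability at least $2/3$ there are three pendant branches, and those based at the same point have distinct components.

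Let $\ell=\lfloor R/40\rfloor$ and $Z=40Mk\Z^d\cap B_\ell$, so that $|Z|\geq cM^d$. Call $z\in Z$ \emph{good} if the translate by $z$ of the last event occurs together with $\uniq_{s_1}(z,3k)$. By~\eqref{eq:good_level}, each $z$ is good with probability at least $1/2$.

Stop the three branches of a good vertex $z$ when they first reach $\partial B_{5\ell}$. Then
\begin{equation}\label{eq:separated}
\text{no $s_2$-open path in $B_{7\ell}\setminus B(z,3k)$ joins two of their endpoints.}
\end{equation}
Indeed, $B_{7\ell}\subset B(x,R/2)$ for all $x\in z+X$. For two branches at the same point, such a path would merge their components. If they are based at $x\neq y$, the second one avoids $b_x$. Such a path would then put it in the component of the first, and this component would meet $b_y$.

\smallskip
\emph{Step 3: counting.}
Let $\mathcal Y$ be the set of clusters of $\omega_{s_2}$ in $\{y:3\ell\leq|y|\leq7\ell\}$ that contain a vertex of $\partial B_{5\ell}$ with an $s_1$-open arm of length $\ell$. Every stopped branch ends in one of them. By Lemma~\ref{lemma:fat}, $|\mathcal Y|\leq C\delta^{-3d}$ outside an event of probability $n^{-d}$.

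Form a graph from the $s_1$-open edges of $B_{5\ell}$ as follows. Contract $B(z,3k)$ to a vertex $\hat z$ for each good $z$. Contract $Y\cap\partial B_{5\ell}$ to a \emph{marked} vertex for each $Y\in\mathcal Y$. The branches of a good $z$ join $\hat z$ to three marked vertices. We claim that these lie in distinct components once $\hat z$ is removed.

Otherwise, take a self-avoiding path between two of them that avoids $\hat z$, possibly of length zero. It consists of $s_1$-open segments between contracted sets. If it passes through $\hat z'$, the vertices at which it enters and leaves $B(z',3k)$ have $s_1$-open arms of length $3Mk$. They are therefore joined by an $s_2$-open path in $B(z',30Mk)$, which is disjoint from $B(z,3k)$. At a marked vertex, we can use a path in the corresponding cluster $Y$. We obtain a path that contradicts~\eqref{eq:separated}.

In each component of the contracted graph that has a marked vertex, take a minimal tree containing all its marked vertices. The leaves of these trees are marked, and every $\hat z$ has degree at least three in one of them. So there are at most $|\mathcal Y|$ good vertices. Taking expectations gives $cM^d\leq C\delta^{-3d}+1$, which contradicts the choice of $M$.
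\end{proof}

\section{Influence of boxes}\label{sec:influence}

In this section we prove Proposition~\ref{prop:main}. Set $r_*=\lceil n^{1/3}\rceil$. The main step raises the probability $\delta$ of Proposition~\ref{prop:two_point} to almost one.

\begin{prop}\label{prop:boost}
If $\gamma_0=\gamma_0(d)$ is small enough, then for $s\geq\frac12\kappa^{1/5}$,
\[
\P_s\big[B_\sigma\lra B(r_*e_1,\sigma)\text{ in }B_{2Nr_*}\big]\geq1-C\kappa^{1/8}.
\]
\end{prop}

We first choose a connection event with small boundary effects. Let $w=\lceil n^{1/9}\rceil$ and, for $0\leq j\leq w+1$, let
\[
F_j(s)=\P_s\big[B_{2jw}\lra B(r_*e_1,2jw)\text{ in }B_{Nr_*+2jw}\big].
\]
These functions increase with $j$, so some $j\in\{1,\dots,w\}$ satisfies
\begin{equation}\label{eq:pigeonhole}
\int_0^1(F_{j+1}-F_{j-1})\dd s\leq2/w.
\end{equation}
Fix this $j$. Call the two boxes $S$ and $S'$, and the domain $\Lambda$. Let $f_s$ be the indicator that $S\lra S'$ in $\Lambda$ at level $s$, and let $F=F_j$ be its mean. It suffices to prove Proposition~\ref{prop:boost} for $F$. We know that $F(s_0)\geq\delta$.

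Consider the Hilbert norm
\[
\|g\|^2=c_0\int_\R|\hat g(\xi)|^2|\xi|^{-1/2}\dd\xi
\]
on functions of a real variable. By scaling, we can choose $c_0$ so that $\|\one_I\|^2=|I|^{3/2}$ for every interval $I$. We need one further property:
\begin{equation}\label{eq:norm}
\text{if $g$ is identically $1$ or $-1$ on an interval $I$, then }\|g\|^2\geq c|I|^{3/2}.
\end{equation}
To see this, rescale a fixed smooth bump to a function $\psi$ supported on $I$. Parseval's identity and the Cauchy-Schwarz inequality give $c|I|=|\int g\psi|\leq C\|g\|\,|I|^{1/4}$.

Fix $s_0\leq\alpha<\beta\leq1$. Let $\Phi$ be the random function equal to $f_s$ for $s\in[\alpha,\beta]$ and to zero elsewhere. For $Q\subset\Z^d$, put $\Delta_Q=\Phi-\Phi^Q$. Since $f_s$ increases with $s$, we have $\Delta_Q=\pm\one_{I_Q}$ for a random interval $I_Q\subset[\alpha,\beta]$. By~\eqref{eq:cov} and~\eqref{eq:russo}, every family of disjoint sets $Q$ satisfies
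\begin{equation}\label{eq:total}
\sum_Q\E|I_Q|\leq\int_\alpha^\beta\sum_x\infl_x(f_s)\dd s\leq2F(\beta).
\end{equation}
We write $\E_D$ for the average over the variables in $D$, with all others fixed.

\begin{lemma}\label{lemma:contraction}
Let $Q=B(x,r)$ with $n^{1/40}\leq r\leq n^{1/10}$, and let $D=B(x,M^3r)\setminus Q$. If $B(x,M^3r)\subset\Lambda\setminus(S\cup S')$, then
\[
\|\E_D\Delta_Q\|^2\leq(1-c_1)\,\E_D\|\Delta_Q\|^2+C\kappa^{1/2}\,\E_D|I_Q|,
\]
where $c_1>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix all variables outside $D$, including both samples in $Q$. Put $a^2=\E_D\|\Delta_Q\|^2$, and suppose that $\|\E_D\Delta_Q\|^2>(1-c_1)a^2$. Two independent copies of $\Delta_Q$ are then at mean squared distance less than $2c_1a^2$. Hence some value $\Delta_0=\pm\one_{I_0}$ satisfies
\[
\E_D\|\Delta_Q-\Delta_0\|^2\leq2c_1a^2.
\]
For small $c_1$, the triangle inequality gives $a^2\leq4\|\Delta_0\|^2=4|I_0|^{3/2}$.

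The set $I_0\setminus I_Q$ consists of at most two intervals, so~\eqref{eq:norm} gives $\|\Delta_Q-\Delta_0\|^2\geq c|I_0\setminus I_Q|^{3/2}$. If $c_1$ is small enough, Markov's inequality shows that $|I_0\setminus I_Q|<|I_0|/4$ with probability greater than $1-10^{-3}$. On this event, $I_Q$ contains the middle half of $I_0$.

At each level in $I_Q$, two configurations that differ only inside $B(x,2r)$ disagree on whether $S$ is connected to $S'$. Thus $[s,s+3\kappa]\subset I_Q$ implies the event $\cut(s)$, centered at $x$. Proposition~\ref{prop:cut} forces $|I_0|<6\kappa$. Since $\E_D|I_Q|\geq|I_0|/2$, we conclude that
\[
\|\E_D\Delta_Q\|^2\leq a^2\leq4|I_0|^{3/2}\leq C\kappa^{1/2}\,\E_D|I_Q|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boost}]
The function $\Phi$ depends on finitely many independent variables. Its orthogonal Efron-Stein decomposition is $\Phi=\sum_{\mathcal S}\Phi_{\mathcal S}$, where
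\[
\Phi_{\mathcal S}=\prod_{x\in\mathcal S}(1-\E_{\{x\}})\prod_{x\notin\mathcal S}\E_{\{x\}}\,\Phi.
\]
Define a finite measure on sets of vertices by $\mu(\mathcal S)=\E\|\Phi_{\mathcal S}\|^2$. For disjoint $Q$ and $D$, orthogonality gives
\begin{equation}\label{eq:spectral}
\tfrac12\,\E\|\E_D\Delta_Q\|^2=\mu\big[\mathcal S\cap Q\neq\emptyset,\ \mathcal S\cap D=\emptyset\big].
\end{equation}
Taking $Q=\Z^d$ and $D=\emptyset$, we find
\begin{equation}\label{eq:variance}
\mu[\mathcal S\neq\emptyset]\geq(\beta-\alpha)^{3/2}F(\alpha)\big(1-F(\beta)\big).
\end{equation}
We now bound the left-hand side from above.

\smallskip
\emph{Sets near the boundary.}
Let $Q_1$ and $Q_2$ be the sets of vertices within distance $w$ of $\Lambda^c$ and of $S\cup S'$, respectively. Shrinking $\Lambda$ by $2w$ gives a smaller connection event that does not depend on $Q_1$. Enlarging $S$ and $S'$ by $2w$ gives a larger one that does not depend on $Q_2$. Therefore
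\[
\E|f_s-f_s^{Q_1}|\leq2(F_j-F_{j-1})(s),\qquad\E|f_s-f_s^{Q_2}|\leq2(F_{j+1}-F_j)(s).
\]
As $\|\Delta_Q\|^2\leq|I_Q|$, \eqref{eq:pigeonhole} and~\eqref{eq:spectral} give $\mu[\mathcal S\cap(Q_1\cup Q_2)\neq\emptyset]\leq2/w$.

\smallskip
\emph{Sets in the interior.}
Let $q=2M^4+1$. Consider nested tilings of $\Z^d$ by cubes of side $q^i$, for the levels $i$ at which these cubes have radius between $n^{1/40}$ and $n^{1/10}$. There are at least
\[
cN/\log M\geq cN^{1/4}/\gamma_0
\]
such levels. Translate all tilings by one vector, chosen uniformly in a cube of the top level. Call a cube \emph{interior} if its distance from $\Lambda^c\cup S\cup S'$ exceeds $w/2$. Lemma~\ref{lemma:contraction} applies to interior cubes, and their subcubes are interior.

Let $\mathcal N_i$ be the number of interior cubes of level $i$ that meet $\mathcal S$, integrated with respect to $\mu$ and averaged over the translation. Call such a cube $B(x,r)$ \emph{isolated} if $\mathcal S$ avoids $B(x,M^3r)\setminus B(x,r)$. Let $\mathcal N_i^{\rm iso}$ be the contribution of the isolated cubes. By~\eqref{eq:spectral}, Lemma~\ref{lemma:contraction} and~\eqref{eq:total},
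\[
\mathcal N_i\leq F(\beta)\quad\text{and}\quad\mathcal N_i^{\rm iso}\leq(1-c_1)\mathcal N_i+C\kappa^{1/2}F(\beta).
\]

Let each interior cube of level $i+1$ that meets $\mathcal S$ share one unit equally among its children that meet $\mathcal S$. Given the tiling of level $i$, the next tiling is uniform among its $q^d$ possible positions. A cube that is not isolated therefore has a sibling meeting $\mathcal S$ with probability at least $1/2$. It receives at most $3/4$ on average. Hence
\[
\mathcal N_{i+1}\leq\tfrac34\mathcal N_i+\tfrac14\mathcal N_i^{\rm iso}\leq\big(1-\tfrac{c_1}4\big)\mathcal N_i+C\kappa^{1/2}F(\beta).
\]
We now fix $\gamma_0$ so small that $(1-c_1/4)$ raised to the number of levels is at most $\kappa=\exp\{-\gamma_0N^{1/4}\}$. At the top level, $\mathcal N_i\leq C\kappa^{1/2}F(\beta)$. Every non-empty $\mathcal S$ that avoids $Q_1\cup Q_2$ meets an interior cube of that level. Thus
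\[
\mu[\mathcal S\neq\emptyset]\leq C\kappa^{1/2}F(\beta)+2/w.
\]

\smallskip
\emph{Conclusion.}
Take $\beta=\alpha+\kappa^{1/4}$. By~\eqref{eq:variance},
\[
F(\alpha)\big(1-F(\beta)\big)\leq C\kappa^{1/8}F(\beta)+n^{-1/10}.
\]
Since $F(\alpha)\geq\delta\geq4n^{-1/10}$, either $F(\beta)\geq1/2$ or $F(\beta)\geq2F(\alpha)$. Starting from $s_0$, the function $F$ reaches $1/2$ within $N$ such steps. One more step gives $1-F\leq C\kappa^{1/8}$. The final level is at most $s_0+(N+1)\kappa^{1/4}\leq\frac12\kappa^{1/5}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Proposition~\ref{prop:unique}, there exists $s\in[s_*/2,s_*/2+\kappa]$ such that $\uniq_s(0,\sigma)$ fails with probability at most $\kappa$. Let $\ell=Nr_*$, and identify $\Z^2$ with $\Z^2\times\{0\}^{d-2}$. Declare $x\in\ell\Z^2$ \emph{occupied} if the following hold for every $y\in r_*\Z^2\cap B(x,\ell)$:
\begin{itemize}
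\item the event $\uniq_s(y,\sigma)$ occurs;
\item for each of the four neighbors $y'$ of $y$ in $r_*\Z^2$, an $s$-open path in $B(y,2\ell)$ joins $B(y,\sigma)$ to $B(y',\sigma)$.
\end{itemize}
By Proposition~\ref{prop:boost}, a site is unoccupied with probability at most $CN^2\kappa^{1/8}\leq\kappa^{1/9}$. Its state depends only on $W$ in $B(x,4\ell)$.

The endpoints of the paths above have arms of length $M\sigma$, so the uniqueness events join consecutive paths at level $s+\kappa\leq s_*$. A path of occupied sites from $x$ to $x'$ therefore yields an $s_*$-open path from $B(x,\sigma)$ to $B(x',\sigma)$, within distance $3\ell$ of those sites. This open path can start at any vertex of $B(x,\sigma)$ with an $s$-open arm of length $M\sigma$.

By the Peierls argument for finitely dependent percolation on $\Z^2$, the origin lies on an infinite occupied path with probability at least $1-\kappa^c$. This gives (a) and (b). The same argument shows that $[-2n^2,2n^2]\times[-\sqrt n/2,\sqrt n/2]$ has an occupied lengthwise crossing outside an event of probability $Cn^2e^{-c\sqrt n/\ell}$. This gives (c).
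\end{proof}

\section{Sharp thresholds}\label{sec:thresholds}

\begin{proof}[Proof of Theorems~\ref{t:window} and~\ref{t:length}]
Write $p_c=p_c(t)$. For large $n$, let $T=N^2$ and $\varepsilon_n'=\kappa(n)^{1/6}$. By Lemma~\ref{lemma:truncation}, the configurations $\underline\eta^T$, $\eta_t$ and $\overline\eta^T$ agree on $B_n$ outside an event of probability $n^{-2d}$.

Suppose that $\underline\eta^T$ satisfies~\eqref{eq:H} at some $p\leq p_c$. Then the hypothesis of~\eqref{eq:criterion} fails for $k=3T$, so Lemma~\ref{lemma:transfer} applies. We have $e^{2c_*t}T^Cs_*\leq\varepsilon_n'$ and $\underline\eta^T\leq\eta_t$. Parts (a) and (c) of Proposition~\ref{prop:main} therefore give
\begin{equation}\label{eq:super_slab}
\P_{p+\varepsilon'_n,t}[\Slab_n\text{ contains an infinite open path}]>0
\end{equation}
and, for $n\geq2\lambda$,
\begin{equation}\label{eq:super_cross}
\P_{p+\varepsilon'_n,t}[H(\lambda n,n)]\geq1-1/n.
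\end{equation}
For the last bound, we translate the tube so that it runs through the middle of the box.

Suppose instead that $\underline\eta^T$ violates~\eqref{eq:H} at $p$. Then $\overline\eta^T$ has $\theta_n\leq2n^{-2d}$. Since $\eta_t\leq\overline\eta^T$, \eqref{eq:criterion} gives
\begin{equation}\label{eq:sub}
\P_{p,t}[0\lra\partial B_m]\leq Ce^{-cm/n}\quad\text{for all }m.
\end{equation}

The violation of~\eqref{eq:H} is an open condition in $p$, and it excludes percolation by~\eqref{eq:sub}. Hence~\eqref{eq:H} holds at $p_c$, and so do~\eqref{eq:super_slab} and~\eqref{eq:super_cross}. On the other hand, \eqref{eq:super_slab} shows that~\eqref{eq:H} fails for every $p<p_c-\varepsilon_n'$, so~\eqref{eq:sub} holds there.

Given a small $\varepsilon$, let $n$ be the least integer with $\varepsilon'_n<\varepsilon$. Then $\log n\leq C\log^4(1/\varepsilon)$, and Theorem~\ref{t:length} follows from~\eqref{eq:sub} and~\eqref{eq:super_slab}.

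Finally, choose $\gamma=\gamma(d)$ so small that $\varepsilon_n\geq\varepsilon_n'$ and $L(\varepsilon_n)\leq\sqrt n$. The second limit in~\eqref{eq:window} follows from~\eqref{eq:super_cross}. The first follows from~\eqref{eq:decay} and a union bound over one face of the box.
\end{proof}

\section{Further models}\label{sec:further}

So far we used that the model lies between two local factors. For the threshold window, an approximation without any ordering is enough.

\begin{teo}\label{t:general}
Let $(\eta_p)$ be a stochastically increasing family of translation-invariant site percolation models on $\Z^d$, $d\geq2$, indexed by an open interval that contains its critical point $p_c$. Suppose that there are $K,a>0$ with the following property. For every $T\geq2$, there is a $K$-regular family $(\eta_p^T)$ of range $T$ that can be coupled with $\eta_p$ so that
\[
\P[\eta_p^T(x)\neq\eta_p(x)]\leq Ke^{-T^a}\quad\text{for all $x$ and $p$}.
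\]
Then~\eqref{eq:window} holds for this family, with $\gamma$ depending only on $d$.
\end{teo}

\begin{proof}
At scale $n$ we use $T=\lceil N^{2/a}\rceil$. For large $n$, the configurations $\eta_p$ and $\eta_p^T$ then agree on $B_{3n^4}$ outside an event of probability $n^{-2d}$. Write $\theta_n(p)$ for the arm probabilities of $\eta_p$, and keep the notation $\varepsilon_n'=\kappa(n)^{1/6}$.

We first claim that $\theta_n(p_c)\geq2n^{-2d}$. Otherwise, continuity in $p$ for $\eta_p^T$ gives $\theta_n(p)\leq4n^{-2d}$ for some $p>p_c$. Let $a_k=\P_p[B_k\lra\partial B_{2k}]$. A crossing at scale $10k$ crosses two well-separated annuli of scale $k$, chosen among boundedly many. Approximating with range $k$, we get the standard recursion
\[
a_{10k}\leq Ca_k^2+CKk^de^{-k^a}.
\]
As $a_n\leq Cn^{-d}$, it implies $a_{10^in}\to0$, contradicting $p>p_c$. Proposition~\ref{prop:main}(c) and Lemma~\ref{lemma:transfer} now give the second limit in~\eqref{eq:window}.

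Next, suppose that $\theta_n(p)\geq2n^{-2d}$ for $p=p_c-3\varepsilon_n'$. Let $n_i=n^{4^i}$, $p_0=p$ and $p_{i+1}=p_i+\varepsilon'_{n_i}$. For large $n$, all $p_i$ are at most $p_c-\varepsilon_n'$. Let $q_i$ be the probability, at $p_i$, that some vertex of $B_n$ has an arm of length $n_i$. Proposition~\ref{prop:main}(a) and Lemma~\ref{lemma:transfer} give $q_1\geq3/4$.

If $i\geq1$ and $q_i\geq1/2$, then $\theta_{n_i}(p_i)\geq2n_i^{-2d}$. Apply Proposition~\ref{prop:main}(b) at scale $n_i$, with $S=B_n$ and $k=2n_{i+1}$, followed by Lemma~\ref{lemma:transfer}. This yields
\[
q_{i+1}\geq q_i-\kappa(n_i)^c-2n_i^{-2d}.
\]
For large $n$ the errors sum to less than $1/4$, so $q_i\geq1/2$ for all $i\geq1$. This implies percolation at $p_c-\varepsilon_n'$, which is impossible. Hence $\theta_n(p_c-3\varepsilon_n')<2n^{-2d}$ for all large $n$. Applying this at scale $\lfloor\lambda n\rfloor-1$ and taking a union bound gives the first limit.
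\end{proof}

As an example, consider the upper invariant measure of the contact process, with infection rate $p$ per neighbor and recovery rate $1-p$. A site is open when its dual process survives forever. Let $\eta_p^T(x)$ indicate that the dual process of $x$, restricted to $B(x,T)$, survives for time $\sqrt T$. This is a local factor, increasing in the infection marks and decreasing in the recovery marks. The Poincar\'e inequality and Russo's formula for Poisson processes~\cite{lp} give~\eqref{eq:regular} with $K=2$.

On compact subsets of the survival phase, the probability of dying out at a finite time larger than $u$ is at most $C'e^{-c'u}$, with uniform constants~\cite{gama}. Together with the bound on sequences of marks used in Lemma~\ref{lemma:truncation}, this gives the required approximation for any $a<1/2$. Theorem~\ref{t:general} therefore applies to the stationary contact process whenever its percolation threshold lies in the interior of the survival phase.

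\end{document}
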